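# How rotational invariance limits black-box optimization of spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient algorithms for mixed $p$-spin glasses reach an explicit energy $\mathrm{ALG}$ and are conjectured to go no further. The known matching hardness results require the algorithm to be stable under perturbations of its input. For gradient methods, this restricts the running time to be at most logarithmic in the dimension $d$. We remove the stability assumption in the oracle model. On the sphere, no algorithm that makes $o(d^3)$ adaptive linear measurements of the Hamiltonian exceeds $\mathrm{ALG}$, even with unlimited computation. This covers $o(d^2)$ gradient evaluations, and the order $d^3$ is optimal for the cubic model. On the cube, the same holds for $o(d^2)$ measurements. The proof extends the polynomial approximation barrier of kernel regression to adaptively collected data.

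## 1 Introduction

A mixed $p$-spin glass is a Gaussian random function whose covariance is an inner product kernel. It is a standard model of non-convex optimization in high dimensions. The algorithms of Subag [1], Montanari [2] and El Alaoui, Montanari and Sellke [3] reach an energy $\mathrm{ALG}$, which is often strictly below the maximum. Huang and Sellke [4, 5] proved that algorithms depending on the disorder in a Lipschitz way cannot do better, and the same is conjectured for all efficient algorithms.

Stability is a serious restriction. Gradient dynamics can amplify a perturbation exponentially in time, so these results do not cover gradient descent or simulated annealing after $d^{0.01}$ passes. In convex optimization, lower bounds are usually proved in an oracle model, which counts evaluations of the objective and assumes nothing else. We ask for the analogous statement:

> *Can an arbitrary algorithm exceed $\mathrm{ALG}$ with a polynomial number of evaluations that is too small to read the whole Hamiltonian?*

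Our starting point is the *polynomial approximation barrier* of Donhauser, Wu and Yang [6]. Independent points in high dimensions are nearly orthogonal. Hence the high-order Taylor terms of a rotationally invariant kernel are negligible, and the kernel interpolant is essentially a low-degree polynomial. After evaluating a Gaussian function, an algorithm knows exactly such an interpolant, namely the posterior mean. Its evaluation points are far from independent, but we show that the barrier survives around a suitable moving center. As a result, $\mathrm{ALG}$ cannot be exceeded by

- any algorithm on the sphere that uses $o(d^3)$ values, $o(d^2)$ gradients or $o(d)$ Hessians;
- Langevin dynamics on the sphere run for time $o(d)$;
- any algorithm on the cube that uses $o(d^2)$ values, including simulated annealing with $o(d)$ sweeps and any schedule.

For the spherical cubic model, this determines the oracle complexity of every energy between $\mathrm{ALG}$ and the maximum up to a constant factor.

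Section 2 describes the model and earlier work. Section 3 states the results and sketches the argument. Complete proofs are in the appendices.

## 2 Problem setting

### 2.1 Spin glasses and their algorithmic thresholds

Let $\xi(t)=\sum_{p=2}^D\xi_pt^p$, and let $G=(G_p)$ be a standard Gaussian vector in $\mathcal E=\bigoplus_{p=2}^D(\mathbb R^d)^{\otimes p}$. The Hamiltonian is
$$H(x)=H_G(x)=d^{-1/2}\sum_{p=2}^D\sqrt{\xi_p}\,\langle G_p,x^{\otimes p}\rangle,\qquad \mathbb E H(x)H(x')=\xi(\langle x,x'\rangle)/d .$$
We maximize $H$ over the unit sphere or over the cube $\{\pm d^{-1/2}\}^d$. On the sphere, the threshold is
$$\mathrm{ALG}_{\rm sph}=\int_0^1\sqrt{\xi''(t)}\,dt .$$

For the cube, let $\gamma\ge0$ be a step function on $[0,1]$, not necessarily monotone. Put $\phi(1,x)=|x|$. If $\gamma$ equals $h$ on $[t,t')$, put
$$\phi(t,x)=h^{-1}\log\mathbb E\exp\Big(h\,\phi\big(t',x+\sqrt{\xi'(t')-\xi'(t)}\,g\big)\Big),\qquad g\sim N(0,1),\tag{1}$$
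which is read as a plain expectation when $h=0$. The threshold is the extended Parisi formula of [3]:
$$\mathrm{ALG}_{\rm cube}=\inf_\gamma\mathsf P(\gamma),\qquad \mathsf P(\gamma)=\phi(0,0)-\frac12\int_0^1t\,\xi''(t)\gamma(t)\,dt .$$

### 2.2 Prior work on the hardness of exceeding the threshold

Subag's algorithm [1] reaches $\mathrm{ALG}_{\rm sph}-\varepsilon$ with $O_\varepsilon(1)$ Hessian evaluations. Message passing [3] reaches $\mathrm{ALG}_{\rm cube}-\varepsilon$ in $O_\varepsilon(1)$ iterations, provided the variational problem has a minimizer in the function class used there.

Gamarnik, Jagannath and Wein [7] used the overlap gap property to keep low-degree polynomials and short-time Langevin dynamics away from the maximum. The closest results to ours are those of Huang and Sellke. They obtain the sharp value $\mathrm{ALG}$ for stable algorithms, for even models on both domains [4] and for general spherical models [5].

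Oracle lower bounds without stability are known in related settings. Addario-Berry and Maillard [8] found the threshold of the continuous random energy model, where a tree structure provides independence. Simchowitz, El Alaoui and Recht [9] treated matrix-vector queries for eigenvector problems. For isotropic Gaussian functions, Benning and Döring [10] described gradient span algorithms with a fixed number of steps. We know of no earlier proof of the bound $\mathrm{ALG}$ for unrestricted algorithms with polynomially many gradient evaluations.

### 2.3 Our problem setting

- **(A.1) Mixture.** The polynomial $\xi$ is fixed and nonzero, and $\xi_p\ge0$. Odd terms are allowed.
- **(B.1) Measurements.** An algorithm chooses $\ell_1,\dots,\ell_n\in\mathcal E$ one at a time and observes $\langle G,\ell_t\rangle$ exactly. It then outputs a point $X$ of the domain.
- **(B.2) Computation.** Each $\ell_t$, and $X$, is an arbitrary measurable function of the earlier answers and an independent random seed.

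A value of $H$ costs one measurement, a gradient costs $d$, and a Hessian costs at most $d^2$. Reading one coefficient of $G$ also costs one measurement.

## 3 Main results

### 3.1 Hardness on the sphere for $n\ll d^3$

**Theorem 1 (Oracle barrier on the sphere).** *Assume (A.1) and (B.1)–(B.2). For every $\varepsilon>0$ there is $c=c(\xi,\varepsilon)>0$ such that, for $d\ge1/c$, every algorithm on the sphere with $n\le cd^3$ satisfies*
$$\Pr\big(H(X)\ge \mathrm{ALG}_{\rm sph}+\varepsilon\big)\le e^{-cd}.$$

Together with [1], this shows that the best achievable energy is exactly $\mathrm{ALG}_{\rm sph}$ throughout the range $d^2\ll n\ll d^3$.

**Proof sketch.** We follow the conditional mean $m_t$ of the final output after $t$ measurements. By revealing $o(d)$ nats of extra information in total, we ensure at all times that independent samples of $X-m_t$ have inner products of order roughly $d^{-1/2}$.

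The mechanism of [6] now applies. Taylor terms of order $k+1$ around $m_t$ are spread over roughly $d^{k+1}$ directions of $\mathcal E$, so $o(d^{k+1})$ measurements do not see them. For $k=2$, every move of $m_t$ therefore gains only linear and quadratic terms, even if the move is a macroscopic jump. Gaussian comparison bounds these gains, and their sum is at most $\mathrm{ALG}_{\rm sph}$. Appendix A gives the proof.

**Corollary 2.**

1. *Let $X_t$ follow Langevin dynamics on the sphere, with generator $d^{-1}\Delta_{\rm sph}+b(t)\langle\nabla_{\rm sph}H,\nabla_{\rm sph}\,\cdot\,\rangle$. Assume that $X_0$ is independent of $G$ and that the schedule $b$ is bounded uniformly in $d$. If $T=o(d)$, then $\Pr(H(X_T)\ge\mathrm{ALG}_{\rm sph}+\varepsilon)\to0$.*
2. *Let $\xi(t)=t^3$. Fix an energy strictly between $\mathrm{ALG}_{\rm sph}=2\sqrt{2/3}\approx1.633$ and the limiting maximum $\approx1.657$ [11]. The number of measurements needed to reach it with probability $1/2$ is $\Theta(d^3)$. The number of gradient evaluations needed is $\Theta(d^2)$.*

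### 3.2 Hardness on the cube for $n\ll d^2$

**Theorem 3 (Oracle barrier on the cube).** *Assume (A.1) and (B.1)–(B.2). For every $\varepsilon>0$ there is $c=c(\xi,\varepsilon)>0$ such that, for $d\ge1/c$, every algorithm on the cube with $n\le cd^2$ satisfies*
$$\Pr\big(H(X)\ge \mathrm{ALG}_{\rm cube}+\varepsilon\big)\le e^{-cd}.$$

A single-site Glauber or Metropolis update needs one measurement. The theorem therefore covers $cd$ sweeps in total, with arbitrary temperatures, restarts and interacting replicas. It is proved in Appendix B.

### 3.3 Discussion of theoretical results

| Restriction on the algorithm | Domain | Gradient steps covered | Energy bound | Paper |
|---|---|---|---|---|
| low degree, or short-time dynamics | both | at most $O(\log d)$ | below the maximum | [7] |
| stability | both | at most $O(\log d)$ | $\mathrm{ALG}$ | [4, 5] |
| $o(d^3)$ measurements | sphere | $o(d^2)$ | $\mathrm{ALG}$ | Theorem 1 |
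| $o(d^2)$ measurements | cube | $o(d)$ | $\mathrm{ALG}$ | Theorem 3 |

**Scope.** The two kinds of restriction are incomparable. A stable algorithm may read all of $G$, while ours may be discontinuous and computationally unbounded.

**Origin of the tools.** The near-orthogonality argument in [6] builds on El Karoui [12], and the scale $d^{k+1}$ appears in Ghorbani et al. [13]. Removing correlations by revealing a little information is the pinning method [14, 15]. Our version of it is the optimality condition of a quadratic rate-distortion problem. The uniform concentration step in Section A.4 follows an idea of Subag [16], also used in [5]. The potential in Appendix B comes from the stochastic control view of the Parisi formula [17, 3]. The new step is Proposition 7, which proves the polynomial barrier along the run of an adaptive algorithm.

## 4 Conclusion and future work

The polynomial approximation barrier limits optimization as well as regression. With fewer than order $d^3$ measurements, an algorithm can exploit only local quadratic models of a spin glass, and on the sphere these yield exactly $\mathrm{ALG}_{\rm sph}$.

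**Future work.** Our results do not prove hardness for all polynomial-time algorithms, since $O(d^D)$ measurements reveal $G$. For $D\ge4$, the optimal energy with between $d^3$ and $d^D$ measurements remains open. We also do not know whether the exponent in Theorem 3 is optimal.

## A Proof of Theorem 1

Put $k=2$ for the sphere and $k=1$ for the cube. Sections A.1–A.3 apply to both domains. Constants $C$ depend only on $\xi$, and in Appendix B also on $\gamma$.

A *word* is a tensor $T=v_1\otimes\dots\otimes v_p\in\mathcal E$ whose *letters* $v_i$ have norm at most $2$. For $F\in\mathcal E$, let $\|F\|_*=d^{-1/2}\max_T|\langle F,T\rangle|$, where the maximum is over words. A derivative $\nabla^aH_F(y)[v_1,\dots,v_a]$ is $d^{-1/2}$ times a fixed linear combination of terms $\langle F,T\rangle$, where $T$ contains each $v_i$ once and its other letters are $y$. Hence all derivatives of $H_F$ have operator norm at most $C\|F\|_*$ on the ball of radius $4$. A net argument gives $\mathbb E\|G\|_*^2\le C$ and $\Pr(\|G\|_*>C_0)\le e^{-d}$.

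Besides Gaussian concentration, we use three standard facts.

- *Entropy formula:* $\log\mathbb E_\nu e^f=\sup_\mu\{\mathbb E_\mu f-\mathrm{KL}(\mu\|\nu)\}$.
- *Talagrand's inequality* [18]: a vector of law $\mu$ can be coupled to a standard Gaussian with mean squared distance at most $2\mathrm{KL}(\mu\|N(0,I))$.
- *Sudakov–Fernique* [19]: of two Gaussian processes with equal means, the one with larger increment variances has the larger expected supremum.

A random vector $v$ is *$\beta$-spread with slack $L$* if $\log\mathbb Ee^{\langle\theta,v\rangle}\le|\theta|^2/(4\beta)+L$ for all $\theta$. When $L=0$ we say *$\beta$-spread*. In that case
$$\mathbb Ev=0,\qquad\mathbb Evv^\top\preceq I/(2\beta),\qquad\mathbb E\langle\theta,v\rangle^{2a}\le C_a|\theta|^{2a}\beta^{-a}.$$

The following three lemmas are proved in Appendix C. We write $m(\nu)$ for the mean of a measure $\nu$.

**Lemma 4 (Pinning).** *Let $\mu$ be a probability measure on a finite subset of a Euclidean space, and let $\beta>0$. There is a finite decomposition $\mu=\sum_y\pi_y\nu_y$, depending measurably on $\mu$, in which each $\nu_y$ is $\beta$-spread after centering and*
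$$\sum_y\pi_y\mathrm{KL}(\nu_y\|\mu)\le\beta\sum_y\pi_y|m(\nu_y)-m(\mu)|^2 .$$

**Lemma 5 (Polynomial barrier).** *Let $\Pi$ be a fixed orthogonal projection of rank at most $r$ on $\mathcal E$. Let $T$ be a random word whose letters in $k+1$ given positions are each $\beta$-spread with slack $L$. The letters may be arbitrarily dependent. For every $\beta'>0$,*
$$\mathbb E|\Pi T|^2\le C\Big(\frac{\beta'+L}{\beta}+\sqrt{r/\beta'^{\,k+1}}\Big).$$

A centered Gaussian process $Z$ on $\mathbb R^d$ has *type $(s,\kappa)$* if, for some orthogonal projection $R$,
$$d\,\mathbb EZ(\Delta)Z(\Delta')=s\langle R\Delta,R\Delta'\rangle+\tfrac\kappa2\langle R\Delta,R\Delta'\rangle^2 .$$
Put $U_{s,\kappa}(\rho)=\sqrt{\rho(s+\kappa\rho)}$.

**Lemma 6 (Comparison).** *Let $Z$ have type $(s,\kappa)$ with $0\le s,\kappa\le C$, and let $g\sim N(0,I_d)$.*

*(a) Let $\rho\le C$, let $f$ be bounded on $S\subset\{|\Delta|^2\le\rho\}$, and let $v\ge s+\kappa\rho$. Then $\sup_S(Z+f)$ has variance at most $C/d$, and*
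$$\mathbb E\sup_S(Z+f)\le\mathbb E\sup_{\Delta\in S}\big(\sqrt{v/d}\,\langle g,\Delta\rangle+f(\Delta)\big)+Cd^{-1/2}.$$

*(b) $\mathbb E\sup_{|\Delta|\le2}\big(Z(\Delta)-U_{s,\kappa}(|\Delta|^2)\big)\le Cd^{-1/8}$.*

### A.1 A martingale attached to the algorithm

Suppose the theorem fails for some $\varepsilon$. Then, along a sequence $d\to\infty$, there are algorithms with $1\le n=o(d^{k+1})$ and success probability $e^{-o(d)}$. By fixing the seed, we may assume that they are deterministic. On the sphere, we also round $X$ to a finite $1/d$-net. The event
$$A=\{H(X)\ge\mathrm{ALG}+\varepsilon/2,\ \|G\|_*\le C_0\}$$
still has probability $e^{-o(d)}$. Choose $\lambda=\lambda_d\to0$ so slowly that
$$\lambda\ge d^{-1/10},\qquad n\le\lambda^{2k+4}d^{k+1},\qquad\Pr(A)\ge e^{-\lambda d},$$
and put $\beta=\lambda d$.

From now on, $G$ is conditioned on $A$ under $\mathbb P$, and $\mathbb E$ refers to $\mathbb P$. In particular, the derivatives of $H$ are bounded by $C$. We will contradict the inequality $\mathbb EH(X)\ge\mathrm{ALG}+\varepsilon/2$.

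Fix a large integer $J$ and numbers $1/J\ge\delta_1>\dots>\delta_J>0$ for which the intervals $(\delta_i^2,2\sqrt{\delta_i}]$ are disjoint. Put $\eta=\delta_J^4$. All $o(1)$ terms refer to $d\to\infty$ with these parameters fixed.

We build a filtration $(\mathcal G_t)_{0\le t\le n}$ and the martingale $m_t=\mathbb E[X\mid\mathcal G_t]$ recursively. Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first $t>\sigma_i$ with $|m_t-m_{\sigma_i}|\ge\eta$. Round $t$ has two parts.

1. If $t\ge1$, observe the algorithm's $t$-th measurement. If $t-1=\sigma_i$ for some $i<\lceil\eta^{-3}\rceil$, also observe the derivatives of $H$ of orders $1,\dots,k$ at $m_{t-1}$.
2. Let $\mu_t$ be the law of $X$ under $\mathbb P$ given everything observed so far, and decompose it by Lemma 4. Using fresh randomness, draw a label $Y_t=y$ with probability $\pi_y\nu_y(X)/\mu_t(X)$, and observe it.

Let $\mathcal G_t$ contain the observations of rounds $0,\dots,t$. The extra observations serve only the analysis and do not change the algorithm. In particular $m_n=X$.

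Let $\Pi_t$ be the projection onto the span of all measurement vectors used up to round $t$. Then $\Pi_0=0$, and $\Pi_t$ is $\mathcal G_{t-1}$-measurable. For large $d$, its rank is at most
$$r=n+C\eta^{-3}d^k\le2\lambda^{2k+4}d^{k+1}.$$
We need four properties of this construction.

**(P1) Increments are spread.** Given $\mathcal G_t$, the law of $X$ is $\nu_{Y_t}$. By Jensen's inequality, $m_\sigma-m_\tau$ is $\beta$-spread given $\mathcal G_\tau$, for all stopping times $\tau\le\sigma\le n$.

**(P2) Increments are nearly orthogonal.** Put $\zeta=\max_{s\le t}|\langle m_s,m_t-m_s\rangle|$. By (P1) and the maximal inequality for subgaussian variables, $\mathbb E\zeta\le C\sqrt{\log(n+2)/\beta}=o(1)$.

**(P3) Low derivatives are nearly known.** For $t\ge1$, let $\hat m_t$ be the last point at which extra derivatives were observed by round $t$. Then $|\hat m_t-m_{t-1}|\le\eta$ for all $t$, unless $\sigma_{\lceil\eta^{-3}\rceil}\le n$. Squared martingale increments have total expectation at most $1$, so this exception has probability at most $\eta$. Thus $\mathbb E\max_t|\hat m_t-m_{t-1}|\le3\eta$.

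**(P4) The labels carry little information.** Define a second law $\mathbb Q$, under which $G$ is standard Gaussian. The measurements are the same functions of the history, extended arbitrarily to $\mathbb P$-null histories. The label $Y_t$ is now drawn from $(\pi_y)$, independently of $G$ given the history.

Under $\mathbb Q$ this is an ordinary randomized measurement scheme. By induction, $(I-\Pi_t)G$ is standard Gaussian on $\ker\Pi_t$ given $\mathcal G_t$. The same then holds at stopping times. By Lemma 4 and orthogonality of martingale increments,
$$\mathrm{KL}(\mathbb P\|\mathbb Q)=\log\frac1{\mathbb Q(A)}+\sum_t\mathbb E\log\frac{\nu_{Y_t}(X)}{\mu_t(X)}\le\beta+\beta\sum_t\mathbb E|m_t-m(\mu_t)|^2\le2\beta .$$

### A.2 The polynomial barrier for adaptive measurements

The next result shows that Taylor terms of order greater than $k$ behave as if they had never been measured.

**Proposition 7.** *Let $1\le\tau\le\sigma\le n$ be stopping times. Put $u=m_\tau-m_{\tau-1}$ and $\Delta=m_\sigma-m_\tau$. On an extension of the probability space, there is a standard Gaussian $W\in\mathcal E$, independent of $\mathcal G_\tau$, such that*
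$$\mathbb E\big|\nabla^{a+b}(H-H_W)(y)[u^a,\Delta^b]\big|=o(1)\qquad\text{whenever }a+b\ge k+1,\tag{2}$$
*for every $\mathcal G_\tau$-measurable $y$ in the unit ball. Here $u^a$ denotes $a$ copies of $u$. For $\tau=0$, the same holds with $a=0$ and every $b\ge0$.*

*Proof.* It suffices to show $\mathbb E|\langle G-W,T\rangle|=o(\sqrt d)$ for each word $T$ occurring in (2).

*Step 1: $\mathbb E|\Pi_\tau T|^2=o(1)$.* This is trivial for $\tau=0$. Otherwise, let $p_t=\mathbb P(\tau=t\mid\mathcal G_{t-1})$. Condition on $\mathcal G_{t-1}$ and on $\{\tau=t\}$. The projection $\Pi_t$ is then fixed, and (P1) shows that $u$ and $\Delta$ are $\beta$-spread with slack $\log(1/p_t)$. Moreover,
$$\mathbb P\big(p_\tau<1/(nd)\big)=\sum_t\mathbb E\,p_t1\{p_t<1/(nd)\}\le1/d .$$
Lemma 5 with $\beta'=\lambda^2d$ gives
$$\mathbb E|\Pi_\tau T|^2\le C\big(\lambda+\log(nd)/\beta+1/d\big)=o(1).$$

*Step 2: $\mathbb E|\langle\Pi_\tau G,T\rangle|=o(\sqrt d)$.* For a fixed word $T_0$ and $\theta\in\mathbb R$, property (P4) gives
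$$\exp\big(\theta\langle\Pi_\tau G,T_0\rangle-\tfrac{\theta^2}2|\Pi_\tau T_0|^2\big)=\mathbb E_{\mathbb Q}\big[e^{\theta\langle G,T_0\rangle-\theta^2|T_0|^2/2}\mid\mathcal G_\tau\big].$$
The left side therefore has $\mathbb Q$-mean $1$. Sum over a finite set $\mathcal N$ of words and both signs of $\theta$, apply the entropy formula, and optimize $|\theta|$. For every random $\hat T\in\mathcal N$, this yields
$$\mathbb E|\langle\Pi_\tau G,\hat T\rangle|\le\Big(2\big(2\beta+\log(2|\mathcal N|)\big)\,\mathbb E|\Pi_\tau\hat T|^2\Big)^{1/2}.\tag{3}$$

Take the letters from an $\iota$-net, so that $\log|\mathcal N|\le Cd\log(C/\iota)$. For a small constant $\iota$, multilinearity and (3) give $\mathbb E\|\Pi_\tau G\|_*\le C$. For general $\iota$, rounding the letters of $T$ then gives
$$d^{-1/2}\,\mathbb E|\langle\Pi_\tau G,T\rangle|\le C\iota+C\sqrt{\log(C/\iota)}\,\Big(\iota+\sqrt{\mathbb E|\Pi_\tau T|^2}\Big).$$
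Let $d\to\infty$ and then $\iota\to0$.

*Step 3: construction of $W$.* Let $G'$ be an independent standard Gaussian, and put $\tilde W=(I-\Pi_\tau)G+\Pi_\tau G'$. Under $\mathbb Q$, the vector $\tilde W$ is standard Gaussian and independent of $\mathcal G_\tau$. By data processing and the chain rule, its conditional law given $\mathcal G_\tau$ under $\mathbb P$ has expected divergence at most $2\beta$ from $N(0,I)$.

Apply Talagrand's inequality conditionally on $\mathcal G_\tau$. This gives a standard Gaussian $W$, independent of $\mathcal G_\tau$, with $\mathbb E|W-\tilde W|^2\le4\beta=o(d)$. Now
$$G-W=(\tilde W-W)+\Pi_\tau G-\Pi_\tau G'.$$
Paired with $T$, the first two terms are $o(\sqrt d)$ in $L^1$. The last is $O(1)$, because $G'$ is independent of $\Pi_\tau T$. ∎

### A.3 Decomposition into stages

Since $\sum_t\mathbb E|m_t-m_{t-1}|^2\le1$, some $\delta\in\{\delta_1,\dots,\delta_J\}$ satisfies
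$$\sum_{t=1}^n\mathbb E\,|m_t-m_{t-1}|^2\,1\{\delta^2<|m_t-m_{t-1}|\le2\sqrt\delta\}\le1/J .\tag{4}$$
This property is needed only on the cube. Put $K=\lceil\delta^{-3}\rceil$, so that $K\eta\le2\delta$.

Let $\tau_0=0$. Let $\tau_{j+1}$ be the first $t>\tau_j$ with $|m_t-m_{\tau_j}|\ge\delta$, or $n$ if there is none. Write
$$x_j=m_{\tau_j},\qquad q_j=|x_j|^2,\qquad\Delta_j=x_{j+1}-x_j .$$
Then $\sum_j\mathbb E|\Delta_j|^2\le1$, and hence $\mathbb P(x_K\ne X)\le1/(K\delta^2)\le\delta$. Proposition 7 at time $0$ gives $\mathbb EH(x_0)=o(1)$. Therefore
$$\mathbb EH(X)\le\sum_{j<K}\mathbb E\big[H(x_{j+1})-H(x_j)\big]+C\delta+o(1).\tag{5}$$

If $\tau_j<n$, let $y_{j+1}=m_{\tau_{j+1}-1}$ be the position just before stage $j$ ends. Otherwise let $y_{j+1}=x_{j+1}$. Put $u_{j+1}=x_{j+1}-y_{j+1}$. We always have $|y_{j+1}-x_j|\le\delta$, but the final jump $u_{j+1}$ can be large. Stages with $\tau_j=n$ contribute nothing, so estimates for the gain of stage $j$ are understood on the event $\{\tau_j<n\}\in\mathcal G_{\tau_j}$.

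Let $W_j$ be given by Proposition 7 for $(\tau_j,\tau_{j+1})$. For $j\ge1$, the pair $(y_j,u_j)$ is independent of $W_j$, so $\nabla^aH_{W_j}(y_j)[u_j^a]=O(d^{-1/2})$ in $L^1$. Thus (2) with $b=0$ gives
$$\mathbb E\Big|H(x_j)-\sum_{a\le k}\frac1{a!}\nabla^aH(y_j)[u_j^a]\Big|=o(1).\tag{6}$$
By (P3), the derivatives of orders $1,\dots,k$ at $y_j$ are $\mathcal G_{\tau_j}$-measurable up to an error $C\eta$ in $L^1$. Since $\Delta_j$ has conditional mean zero,
$$\mathbb E\Big|\mathbb E\big[\nabla^{a+1}H(y_j)[u_j^a,\Delta_j]\;\big|\;\mathcal G_{\tau_j}\big]\Big|\le C\eta\qquad(a<k,\ j\ge1).\tag{7}$$

### A.4 The gain of one stage on the sphere

Now let $k=2$, and put
$$g_j=\nabla H(x_j)[\Delta_j]+\tfrac12\nabla^2H(x_j)[\Delta_j^2],\qquad e_j=y_{j+1}-x_j .$$
Evaluated at $x_{j+1}$, the quadratic Taylor polynomials based at $x_j$ and at $y_{j+1}$ differ by at most
$$C|e_j|(|e_j|+|u_{j+1}|)^2\le C\delta(|e_j|^2+|\Delta_j|^2).$$
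We have $|e_j|\le|\Delta_j|$ in all stages but at most one, and $|e_j|\le\delta$ always. Hence (5) and (6) give
$$\mathbb EH(X)\le\sum_{j<K}\mathbb Eg_j+C\delta+o(1).\tag{8}$$

For $|y|\le1$ and $|u|\le2$, define
$$Z_{y,u}^{G,W}(\Delta)=\tfrac12\nabla^2H_G(y)[\Delta^2]+\sum_{b\in\{1,2\}}\ \sum_{a\ge3-b}\frac{\nabla^{a+b}H_W(y)[u^a,\Delta^b]}{a!\,b!}.$$
For $j\ge1$, expand $g_j$ around $y_j$ and use (2) and (7). This gives
$$\mathbb Eg_j\le\mathbb EZ^{G,W_j}_{y_j,u_j}(\Delta_j)+C\eta+o(1).\tag{9}$$

**The law of $Z$ for fixed $y,u$.** Suppose for the moment that $G$ and $W$ are independent standard Gaussians. Let $R$ be the projection onto $\{y,u\}^\perp$. A word in $y,u,R\Delta$ is orthogonal to a word in $y,u,R\Delta'$ unless the projected letters occupy the same positions. So $\Delta\mapsto Z_{y,u}^{G,W}(R\Delta)$ has a type $(s,\kappa)$, where $s$ and $\kappa$ are fixed polynomials in $|y|^2$, $|u|^2$ and $\langle y,u\rangle$.

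If $y\perp u$, the terms with different $(a,b)$ are independent. Their covariances are
$$\frac{\xi^{(a+b)}(|y|^2)\,|u|^{2a}\,\langle R\Delta,R\Delta'\rangle^b}{d\;a!\,b!}.$$
With $\bar q=|y|^2$ and $q=|y+u|^2$, summing over $a$ shows that, up to errors $O(|\langle y,u\rangle|)$,
$$s=\xi'(q)-\xi'(\bar q)-\xi''(\bar q)(q-\bar q),\qquad\kappa=\xi''(q).\tag{10}$$

**Uniformity in $y,u$.** Let $\mathcal C$ be the set of joint laws of $(\Delta,W)$ under which $W$ is standard Gaussian, $|\Delta|\le2$ and $\mathbb E\Delta\Delta^\top\preceq I/(2\beta)$. With $G$ held fixed and $(s,\kappa)$ the type just described, put
$$S(G,y,u)=\sup_{\pi\in\mathcal C}\ \mathbb E_\pi\big[Z^{G,W}_{y,u}(\Delta)-U_{s,\kappa}(|\Delta|^2)\big].$$
We claim that
$$\mathbb E\big(\sup_{y,u}S(G,y,u)\big)_+=o(1).\tag{11}$$

For $\pi\in\mathcal C$ we have $\mathbb E_\pi|\Delta-R\Delta|^2\le1/\beta$. Replacing $\Delta$ by $R\Delta$ inside $Z$ therefore costs at most $C(1+\|G\|_*)\beta^{-1/2}$. Lemma 6(b) now gives $\mathbb E_{\mathbb Q}S(G,y,u)\le o(1)$, uniformly in $y,u$.

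Next, $\|\mathbb E_\pi\Delta\Delta^\top\|_F^2\le2/\beta$. Hence $S$ is $C(d\beta)^{-1/2}$-Lipschitz in $G$. For fixed $\iota>0$ and large $d$, Gaussian concentration gives
$$\mathbb Q\big(S(G,y,u)>\iota\big)\le e^{-\iota^2d\beta/C}.$$
This bound survives a union bound over an $\iota$-net of pairs $(y,u)$, which has $(C/\iota)^{2d}$ points. It also survives conditioning on $A$, which costs a factor $e^\beta$. On $A$, the function $S$ is bounded and $\frac12$-Hölder in $(y,u)$, with constants independent of $d$. Letting $\iota\to0$ proves (11).

**Conclusion of the step.** Given $\mathcal G_{\tau_j}$, the law of $(\Delta_j,W_j)$ belongs to $\mathcal C$. The term $\nabla^2H_G(y_j)$ in (9) differs from the $\mathcal G_{\tau_j}$-measurable matrix $\nabla^2H_G(\hat m_{\tau_j})$ by at most $C\eta$ in $L^1$. Make this substitution, take the conditional expectation, and substitute back. By (11),
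$$\mathbb Eg_j\le\mathbb E\,U_{s_j,\kappa_j}(|\Delta_j|^2)+C\eta+o(1),\tag{12}$$
where $(s_j,\kappa_j)$ is the type associated with $(y_j,u_j)$.

For $j=0$, Proposition 7 replaces $H$ by $H_{W_0}$ in all of $g_0$. Projecting $\Delta_0$ onto $x_0^\perp$ costs $o(1)$. The resulting process has type $(s_0,\kappa_0)=(\xi'(q_0),\xi''(q_0))$, so (12) follows directly from Lemma 6(b).

### A.5 Summing the gains

Put $\bar q_j=|y_j|^2$. By (P2), the relations
$$q_{j-1}\le\bar q_j\le q_j,\qquad|\Delta_j|^2=q_{j+1}-q_j$$
and (10) hold up to errors $O(\zeta)$. Since $K$ is fixed, uniform continuity lets us treat them as exact, at a total cost $o(1)$ in expectation.

Let $w=\sqrt{\xi''}$, which is nondecreasing, and put $B(q,\bar q)=\int_{\bar q}^q(w(t)-w(\bar q))\,dt$. For $j\ge1$,
$$s_j=\int_{\bar q_j}^{q_j}\big(w(t)^2-w(\bar q_j)^2\big)dt\le2w(q_j)B(q_j,\bar q_j)\le2w(q_j)B_j,$$
where $B_j=B(q_j,q_{j-1})$. Likewise $s_0\le2w(q_0)B_0$, where $B_0=\int_0^{q_0}w$. Squaring both sides shows that
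$$U_{s_j,\kappa_j}(q_{j+1}-q_j)\le w(q_j)(q_{j+1}-q_j)+B_j .$$
Since $w(q_j)(q_{j+1}-q_j)+B_{j+1}=\int_{q_j}^{q_{j+1}}w$, the right sides sum to at most $\int_0^{q_K}w\le\mathrm{ALG}_{\rm sph}$.

By (8) and (12), we conclude that $\mathbb EH(X)\le\mathrm{ALG}_{\rm sph}+C/J+o(1)$. For large $J$ this is the desired contradiction. ∎

### A.6 Proof of Corollary 2

For the first statement, take $c$ from Theorem 1 and split $[0,T]$ into $\lfloor cd^2\rfloor$ intervals of length $h$. Consider the diffusion that uses, on each interval, the Euclidean gradient at the start of the interval, projected onto the current tangent space. This is a randomized algorithm with at most $cd^3$ measurements. Conditionally on $\|G\|_*\le C_0$, it succeeds with probability at most $2e^{-cd}$.

For such $G$, the true dynamics satisfy $\mathbb E|X_t-X_s|^2\le C|t-s|$. By Girsanov's theorem, their divergence from the modified dynamics is at most $CdTh=o(d)$. Any event $E$ and laws $P_1,P_2$ satisfy $P_1(E)\log(1/P_2(E))\le\mathrm{KL}(P_1\|P_2)+\log2$. So the true success probability is $o(1)$.

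In the second statement, the lower bounds follow from Theorem 1. For the upper bounds, $O(d^3)$ values or $O(d^2)$ gradients determine a cubic polynomial, which can then be maximized by exhaustive search. ∎

## B Proof of Theorem 3

We use Sections A.1–A.3 with $k=1$. Fix a step function $\gamma\ge0$ with $\mathsf P(\gamma)\le\mathrm{ALG}_{\rm cube}+\varepsilon/4$.

### B.1 A potential function

Let $\mathcal B=[-d^{-1/2},d^{-1/2}]^d$ and $\Gamma(t)=\int_0^t\xi''\gamma$. For $x\in\mathcal B$, define
$$\Phi(t,z)=\frac1d\sum_i\phi(t,\sqrt d\,z_i),\qquad V(t,x)=\inf_z\{\Phi(t,z)-\langle z,x\rangle\}-\frac12\int_t^1s\,d\Gamma(s).$$
By (1), the function $\phi(t,\cdot)$ is even, $1$-Lipschitz and at least $|\cdot|$. Also $|\phi(t,\cdot)-\phi(t',\cdot)|\le C\sqrt{|t-t'|}$. Hence $V$ is bounded and $\frac12$-Hölder in $t$, uniformly in $x$ and $d$. Moreover $V(0,x)\le\mathsf P(\gamma)$ and $V(1,x)\ge0$.

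**Lemma 8.** *For every $\iota>0$ there is $M$, independent of $d$, with the following property. Let $t\le t'$, $x\in\mathcal B$ and $b\sim N(0,(\xi'(t')-\xi'(t))I/d)$. Some $z$ with $|z|\le M$ satisfies*
$$\mathbb E_b\sup_{x'\in\mathcal B}\big[\langle b+z,x'-x\rangle+V(t',x')\big]\le V(t,x)+\frac12\int_t^{t'}(s-|x|^2)\,d\Gamma(s)+\iota .$$
*In particular, $V(t',x)\le V(t,x)$ whenever $t\le t'\le|x|^2$.*

*Proof.* Put $\Lambda=\Gamma(t')-\Gamma(t)$. We first show that, for every $z_0$,
$$\mathbb E_b\Phi(t',z_0+\Lambda x+b)\le\Phi(t,z_0)+\Lambda|x|^2/2 .\tag{13}$$
If $\gamma$ is constant on $[t,t')$, apply the entropy formula to (1) in each coordinate, with the Gaussian increment shifted by $\Lambda\sqrt d\,x_i$. Iterating over the intervals of constancy gives (13).

The function $\phi(t,a)-a$ is nonnegative, nonincreasing in $a\ge0$ and equicontinuous in $t$. It therefore converges uniformly in $t$ as $a\to\infty$. For $|h|\le1$, write $\phi(t,a)-ah=(\phi(t,a)-a)+a(1-h)$, and argue symmetrically for $a<0$. This shows that restricting $a$ to a large bounded interval changes $\inf_a\{\phi(t,a)-ah\}$ by at most $\iota$, uniformly in $t$ and $h$.

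So some $z_0$ of bounded norm attains the infimum in $V(t,x)$ up to $\iota$. Take $z=z_0+\Lambda x$, and bound the infimum in $V(t',x')$ by its value at $z+b$. The left side of the claim is then at most
$$\mathbb E_b\Phi(t',z+b)-\langle z,x\rangle-\frac12\int_{t'}^1s\,d\Gamma(s),$$
and (13) gives the claim. For the last statement, take $x'=x$ and let $\iota\to0$. ∎

### B.2 The gain of one stage on the cube

Call stage $j$ *short* if $|\Delta_j|^2\le\delta$, and *long* otherwise. In a short stage, the quadratic Taylor expansion at $x_j$ has error at most $C\sqrt\delta|\Delta_j|^2$. In a long stage we use (6). Evaluated at $x_{j+1}$, the linear Taylor polynomials based at $x_j$ and at $y_{j+1}$ differ by at most $C\delta|\Delta_j|\le C\sqrt\delta|\Delta_j|^2$. Thus (5) gives
$$\mathbb EH(X)\le\sum_{j<K}\mathbb E\Big[\nabla H(x_j)[\Delta_j]+\tfrac121\{|\Delta_j|^2\le\delta\}\nabla^2H(x_j)[\Delta_j^2]\Big]+C\sqrt\delta+o(1).$$

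Put $\bar y_0=0$. For $j\ge1$, put $\bar y_j=y_j$ if stage $j-1$ is long, and $\bar y_j=x_j$ if it is short. In the short case, $|\bar y_j-y_j|=|u_j|\le2\sqrt\delta$. By (4),
$$\sum_{1\le j<K}\mathbb E|\bar y_j-y_j|^2\le1/J+K\delta^4\le3/J .$$
Together with (7), Cauchy–Schwarz and $\nabla H(0)=0$, this gives $\sum_j\mathbb E\nabla H(\bar y_j)[\Delta_j]\le CJ^{-1/2}$. Proposition 7 applies to all remaining terms. We obtain
$$\mathbb EH(X)\le\sum_{j<K}\mathbb EZ_j(\Delta_j)+CJ^{-1/2}+o(1),\tag{14}$$
where
$$Z_j(\Delta)=\big(\nabla H_{W_j}(x_j)-\nabla H_{W_j}(\bar y_j)\big)[R_j\Delta]+\tfrac121\{|\Delta|^2\le\delta\}\nabla^2H_{W_j}(x_j)[(R_j\Delta)^2].$$
Here $R_j$ is the projection onto $\{x_j,\bar y_j\}^\perp$. Inserting it costs $o(1)$ by (P1).

Put $t_j=\min(|\bar y_j|^2,q_j)$ and $\zeta_j=|\langle\bar y_j,x_j-\bar y_j\rangle|\le\zeta$. Condition on $\mathcal G_{\tau_j}$. On short increments, $Z_j$ agrees with a process of type $(s_j,\xi''(q_j))$. On long increments, it agrees with one of type $(s_j,0)$. In both cases,
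$$s_j=\xi'(q_j)-2\xi'(\langle x_j,\bar y_j\rangle)+\xi'(|\bar y_j|^2)=\xi'(q_j)-\xi'(t_j)+O(\zeta_j).$$

Fix a small $\iota>0$, and split the increments with $x_j+\Delta\in\mathcal B$ into pieces. Let $S_0$ contain the long ones, and put $\theta_0=q_j$. For $i\ge1$ with $q_j+(i-2)\iota\le1$, let $S_i$ contain the short ones with $(i-1)\iota\le|\Delta|^2<i\iota$, and put $\theta_i=\min(q_j+i\iota,1)$. There are $O(1/\iota)$ pieces. The actual increment $\Delta_j$ lies in one of them unless $2\zeta>\iota$, an event that contributes $o(1)$.

By convexity of $\xi'$, the quantity $s+\kappa\rho$ in Lemma 6(a) is at most $\xi'(\theta_i)-\xi'(t_j)+C(\iota+\zeta_j)$ on $S_i$. Removing the excess variance changes the expected supremum by at most $C\sqrt{\iota+\zeta_j}$. Lemmas 6(a) and 8 therefore provide $\mathcal G_{\tau_j}$-measurable vectors $z_i$, with $|z_i|\le M$, such that
$$\mathbb E\Big[\sup_{\Delta\in S_i}\big(Z_j(\Delta)+\langle z_i,\Delta\rangle+V(\theta_i,x_j+\Delta)\big)\,\Big|\,\mathcal G_{\tau_j}\Big]\le V(t_j,x_j)+C(\theta_i-q_j)^2+C\sqrt{\iota+\zeta_j}+o(1).$$

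Each supremum has conditional variance $O(1/d)$. At cost $o(1)$, we may therefore apply this bound at the random index $i$ with $\Delta_j\in S_i$. For that index, we have three estimates.

- By (P1), $\mathbb E|\langle z_i,\Delta_j\rangle|\le CM/(\iota\sqrt\beta)=o(1)$.
- By the choice of $\theta_i$, we have $(\theta_i-q_j)^2\le2\delta|\Delta_j|^2+2\iota^2$.
- We have $V(t_{j+1},x_{j+1})\le V(\theta_i,x_{j+1})+C\sqrt{\iota+\zeta}$. In a short stage, this holds because $t_{j+1}=\theta_i+O(\iota+\zeta)$. In a long stage, $\theta_0-O(\zeta)\le t_{j+1}\le q_{j+1}$, and the monotonicity in Lemma 8 applies.

Letting $d\to\infty$ and then $\iota\to0$ gives
$$\mathbb EZ_j(\Delta_j)\le\mathbb EV(t_j,x_j)-\mathbb EV(t_{j+1},x_{j+1})+C\delta\,\mathbb E|\Delta_j|^2+o(1).$$

### B.3 Summing the gains

The last bound telescopes. Since $t_0=0$, the first term is at most $\mathsf P(\gamma)$. If $x_K=X$, then $|x_K|=1$, so $V(t_K,x_K)\ge V(1,X)\ge0$. The other case has probability at most $\delta$, and $V$ is bounded. By (14),
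$$\mathbb EH(X)\le\mathsf P(\gamma)+CJ^{-1/2}+o(1).$$
For large $J$, this contradicts $\mathbb EH(X)\ge\mathrm{ALG}_{\rm cube}+\varepsilon/2$. ∎

## C Technical lemmas

### C.1 Proof of Lemma 4

Let $F(\nu)=\mathrm{Ent}(\nu)+\beta|m(\nu)|^2$, where $\mathrm{Ent}$ is Shannon entropy. Choose a finite decomposition of $\mu$ that maximizes $\sum_y\pi_yF(\nu_y)$, and discard components of weight zero. A maximizer exists by Carathéodory's theorem and compactness. It can be chosen measurably by the measurable maximum theorem. Comparing it with the trivial decomposition gives the stated inequality.

Let $\nu$ be a component, and let $\nu_1\ll\nu$. For small $h>0$, write $\nu=h\nu_1+(1-h)\nu_2$. Then $\mathrm{KL}(\nu_2\|\nu)=O(h^2)$, so maximality gives
$$0\ge hF(\nu_1)+(1-h)F(\nu_2)-F(\nu)\ge h\big(\beta|m(\nu_1)-m(\nu)|^2-\mathrm{KL}(\nu_1\|\nu)\big)-O(h^2).$$
Hence $\mathrm{KL}(\nu_1\|\nu)\ge\beta|m(\nu_1)-m(\nu)|^2$. By the entropy formula,
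$$\log\mathbb E_\nu e^{\langle\theta,X-m(\nu)\rangle}\le\sup_v\{\langle\theta,v\rangle-\beta|v|^2\}=|\theta|^2/(4\beta).\qquad∎$$

### C.2 Proof of Lemma 5

First suppose that the distinguished letters $v_1,\dots,v_{k+1}$ are $\beta'$-spread, and allow all letters to have norm up to $4$. Let $T'$ be an independent copy of $T$. Cauchy–Schwarz for the Frobenius inner product gives
$$\mathbb E|\Pi T|^2=\mathrm{tr}\big(\Pi\,\mathbb ETT^\top\big)\le\sqrt{r\,\mathbb E\langle T,T'\rangle^2}.$$
The inner product of two words is the product of the inner products of their letters. By Hölder's inequality,
$$\mathbb E\langle T,T'\rangle^2\le C\max_i\mathbb E\langle v_i,v_i'\rangle^{2k+2}\le C\beta'^{\,-(k+1)} .$$
This proves the lemma in the special case.

In general, round $(v_1,\dots,v_{k+1})$ to a finitely valued vector $(\hat v_i)$ with $|\hat v_i|\le2$ and $|\hat v_i-v_i|\le\iota$. Apply Lemma 4 with parameter $\beta'$ to its law, and draw the corresponding label $Y$. The mutual information between $Y$ and the letters is at most $4(k+1)\beta'$. The entropy formula with $\theta=2\beta\,\mathbb E[v_i\mid Y=y]$, averaged over $y$, gives
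$$\beta\,\mathbb E\big|\mathbb E[v_i\mid Y]\big|^2\le4(k+1)\beta'+L .$$

Let $\tilde T$ be obtained from $T$ by replacing each $v_i$ with $\hat v_i-\mathbb E[\hat v_i\mid Y]$. Then
$$\mathbb E|T-\tilde T|^2\le C\big((\beta'+L)/\beta+\iota^2\big).$$
Given $Y$, the new letters are $\beta'$-spread, so the special case applies to $\tilde T$. Letting $\iota\to0$ completes the proof. ∎

### C.3 Proof of Lemma 6

Let $a=R\Delta$ and $a'=R\Delta'$, where $\Delta,\Delta'\in S$. Then
$$d\,\mathbb E(Z(\Delta)-Z(\Delta'))^2=s|a-a'|^2+\kappa\big(|a|^2|a'|^2-\langle a,a'\rangle^2\big)+\tfrac\kappa2(|a|^2-|a'|^2)^2 .$$
The middle bracket is at most $2\rho(|a||a'|-\langle a,a'\rangle)\le\rho|a-a'|^2$. So the increments of $Z$ are dominated by those of
$$\sqrt{v/d}\,\langle g,\Delta\rangle+\sqrt{\kappa/(2d)}\,g_0|R\Delta|^2,$$
where $g_0$ is an independent standard normal variable. Sudakov–Fernique gives the expectation bound in (a). The variance bound follows from Gaussian concentration, since $\mathbb EZ(\Delta)^2\le C/d$.

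For (b), split the range of $|\Delta|^2$ into $O(d^{1/4})$ intervals of length at most $d^{-1/4}$. On each resulting shell, part (a) and $\mathbb E|g|\le\sqrt d$ bound the expected supremum by $Cd^{-1/8}$. Each supremum has standard deviation at most $Cd^{-1/2}$. Taking the maximum over the shells therefore adds at most $Cd^{-1/4}$. ∎
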